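\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cs}{\mathbin{\#}}
\DeclareMathOperator{\Int}{Int}

\title{Surface bundles as branched covers of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed oriented smooth $4$-manifold has a $4$-fold dihedral branched cover which is a surface bundle over a surface. In particular, every closed smooth $4$-manifold is branched covered by a symplectic one. This answers a question motivated by a conjecture of Eliashberg. Using cobordism of branched covers of $S^3$, we also show that with six sheets the cover can be taken simple and branched over a smoothly embedded surface.
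\end{abstract}

\section{Introduction}

This paper concerns the following question: \emph{does every closed $4$-manifold admit a branched covering by a symplectic $4$-manifold?} The question is motivated by a conjecture of Eliashberg \cite[Conjecture~6.2]{E}, and it was studied at the 2018 AIM workshop \emph{Symplectic four-manifolds through branched coverings}; see \cite{ABC}. Its model is a theorem of Sakuma \cite{S} (see also \cite{M87}), by which every closed oriented $3$-manifold has a double branched cover that fibers over the circle.

Auckly, Baykur, Casals, Kolay, Lidman and Zuddas \cite{ABC} gave a positive answer for simply connected $4$-manifolds, which they cover in degree $16$ by the product of a torus and a surface. They also treated some special families with infinite fundamental group, such as the products $S^1\times Y^3$. Products cannot suffice in general, because they admit no map of non-zero degree to a hyperbolic $4$-manifold \cite{KL}. For arbitrary fundamental groups, Fine and Panov \cite{FP} constructed a map of positive degree from a symplectic manifold. Their construction does not give a branched cover, nor a bound on the degree. We answer the question for all $4$-manifolds by proving a $4$-dimensional version of Sakuma's theorem.

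\begin{thm}\label{thm:main}
Let $M$ be a closed connected oriented smooth $4$-manifold. There are double covers
\[X\longrightarrow Q\longrightarrow M,\]
each branched over a smoothly embedded surface, such that $X$ is a surface bundle over a surface, with fiber and base of genus at least $2$. Over the complement of finitely many points of $M$, the composition is an irregular dihedral $4$-fold cover branched over a smooth surface.
\end{thm}

These bundles are aspherical, and they are symplectic by a theorem of Thurston \cite{T}. A non-orientable manifold can first be replaced by its orientation cover, so we obtain the following.

\begin{corollary}\label{cor:symp}
Every closed connected smooth $4$-manifold $M$ is branched covered by a closed aspherical symplectic $4$-manifold. The degree can be taken to be $4$ if $M$ is orientable, and $8$ otherwise.
\end{corollary}

The branch set of a composition of double covers usually has singular points. Our second result removes them, so the answer remains positive for the most restrictive notion of branched cover.

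\begin{thm}\label{thm:smooth}
Let $M$ be a closed connected oriented smooth $4$-manifold and let $d\geq 4$ be even. There is a simple $d$-fold branched cover $X\to M$, where $X$ is a surface bundle with fiber and base of genus at least $2$. Its branch set is a smoothly embedded surface if $d\geq 6$, and an immersed surface whose only singularities are nodes if $d=4$.
\end{thm}

\begin{remark}
In contrast with dimension $3$, a single double cover is not enough: no surface bundle is a double branched cover of $\CP\cs\CP$ (Proposition~\ref{prop:two}). We do not know whether three sheets always suffice, or whether two suffice when $X$ is only required to be symplectic.
\end{remark}

Our approach is suggested by the work of Bais and Kjuchukova on dihedral covers of $S^3$ \cite{BK}. They show that the cobordism groups of such covers are generated by $(2,n)$-torus links, and that a Montesinos move adds a generator without changing the total space. One can therefore settle an existence problem up to cobordism first, and adjust the cover afterwards. We use this argument directly for Theorem~\ref{thm:smooth}. It reduces the obstruction to removing the singular points to a trefoil and a Hopf link, and a signature computation rules out both.

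The proof of Theorem~\ref{thm:main} follows the same order, although it does not depend on the results of \cite{BK}. We construct a double cover of $M$ by cutting along Seifert solids, and separately a quotient of a surface bundle by an involution. The two have the same fundamental group and are cobordant over it, so they are stably diffeomorphic by a theorem of Kreck. The main point is that both constructions absorb $S^2\times S^2$ summands: the first by raising the genus of the branch set, the second by raising the genus of the fiber. Passing to a double cover in order to use stable classification is an idea from the simply connected case \cite{ABC}, and our involutions are modeled on Sakuma's.

\subsection{Paper organization}
Section~\ref{sec:prelim} fixes terminology and states the results we quote. In Section~\ref{sec:bundles} we build surface bundles with a prescribed fundamental class, and in Section~\ref{sec:fold} we study the associated quotients. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:ball} contains the cobordism argument for covers of $S^3$, which is applied in Section~\ref{sec:sing} to prove Theorem~\ref{thm:smooth}.

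\section{Preliminaries}\label{sec:prelim}

Manifolds are smooth and oriented, except that branch surfaces may be non-orientable. Branch surfaces may also be disconnected. Homology has integer coefficients unless stated otherwise. A \emph{surface bundle} has closed connected oriented surfaces as fiber and base. A \emph{handlebody} is $3$-dimensional, and its \emph{meridians} are the simple closed curves on its boundary which bound disks in it.

\subsection{Branched covers}

\begin{definition}
A proper smooth map $p\colon X\to M$ of $n$-manifolds is a \emph{non-singular $d$-fold branched cover} if there is a properly embedded $(n-2)$-submanifold $B_p\subset M$ such that $p$ is an orientation-preserving $d$-fold covering over $M\setminus B_p$, and is modeled on $(t,z)\mapsto(t,z^k)$, $(t,z)\in\mathbb R^{n-2}\times\mathbb C$, near each point over $B_p$. It is \emph{simple} if its monodromy sends each meridian of $B_p$ to a transposition.

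A \emph{branched cover} of a closed $4$-manifold $M$ is a finite-to-one open map $X\to M$ from a closed $4$-manifold which is a non-singular branched cover over the complement of a finite set. A \emph{node} is a transverse double point of the branch set at which the two branches have disjoint transpositions as monodromies.
\end{definition}

As in \cite{BK}, a $4$-fold cover is \emph{irregular dihedral} if its sheets can be identified with the vertices of a square so that the monodromy acts by symmetries and the meridians act by reflections.

Let $e(F)$ denote the normal Euler number of a closed surface $F$ in an oriented $4$-manifold. For a non-singular simple $d$-fold cover $p\colon X\to M$ of closed $4$-manifolds we have
\begin{equation}\label{eq:viro}
\chi(X)=d\,\chi(M)-\chi(B_p),\qquad \sigma(X)=d\,\sigma(M)-\tfrac12\,e(B_p).
\end{equation}
The second formula is due to Viro \cite{V}, and it does not require $B_p$ to be orientable.

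\subsection{Fibrations and stable diffeomorphism}

Recall that an \emph{achiral} Lefschetz fibration may have critical points of both orientations. Its monodromy around each of them is a right- or left-handed Dehn twist along the vanishing cycle. The next result is proved in \cite{EF}; see \cite[Section~4]{Ba} for this formulation.

\begin{theorem}[Etnyre--Fuller]\label{thm:EF}
Every closed connected $4$-manifold $W$ contains a submanifold $N\cong S^1\times D^3$ such that $W\setminus\Int N$ has an achiral Lefschetz fibration over $S^2$, whose restriction to $\partial N=S^1\times S^2$ is the projection. The regular fiber is a compact connected surface with one boundary component.
\end{theorem}

The following is \cite[Theorem~C]{K} for the normal $1$-type $BSO\times K$, combined with the isomorphism $\Omega_4^{SO}(K)\cong\Z\oplus H_4(K)$; see also \cite{KLPT}.

\begin{theorem}[Kreck]\label{thm:kreck}
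Let $Q_0,Q_1$ be closed connected $4$-manifolds whose universal covers are not spin. Let $K$ be an aspherical complex and let $c_i\colon Q_i\to K$ induce isomorphisms of fundamental groups. If $\sigma(Q_0)=\sigma(Q_1)$ and $c_{0*}[Q_0]=c_{1*}[Q_1]$, then for some $k_0,k_1\geq0$ there is an orientation-preserving diffeomorphism
\[Q_0\cs k_0(S^2\times S^2)\cong Q_1\cs k_1(S^2\times S^2).\]
\end{theorem}

\subsection{Simple covers of the 3-sphere}

A simple $d$-fold cover of $S^3$ is described by its branch link, labeled by transpositions. Two such covers, with possibly disconnected total spaces, are \emph{cobordant} if they are the two ends of a non-singular simple cover of $S^3\times[0,1]$. Under split union the cobordism classes form an abelian group $\Gamma_d$, in which inverses are given by mirror images \cite[Section~6]{BPZ}. The group $\Gamma_3$ is the dihedral group of cobordism classes denoted $Cob^{\leftrightarrow}_{D_3}(S^3)$ in \cite{BK}.

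\begin{example}[Two torus links]\label{ex:torus}
Let $d\geq4$. Denote by $t_3$ the $d$-fold cover given by the right-handed trefoil with labels $(1\,2),(2\,3),(1\,3)$. Denote by $t_2$ the one given by the Hopf link with labels $(1\,2),(3\,4)$. Their total spaces are disjoint unions of $3$-spheres. The cones on $t_3$ and $t_2$ are the local models of a generic projection of a complex surface over a cusp and over a node of its branch curve.

We have $3[t_3]=0$ in $\Gamma_d$, since $\Gamma_3\cong\Z_3$ by \cite[Theorem~1]{BK}. We also have $2[t_2]=0$, since the unoriented labeled Hopf link is isotopic to its mirror image.
\end{example}

\begin{theorem}[{Bobtcheva--Piergallini \cite[Section~6.2]{BP}}]\label{thm:BP}
Let $d\geq4$. Two simple $d$-fold covers of $S^3$ with the same connected oriented total space are related by labeled isotopy and by the Montesinos moves. These insert or delete three half twists between strands labeled $(i\,j),(j\,k)$, or two half twists between strands labeled $(i\,j),(k\,l)$, where $i,j,k,l$ are distinct.
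\end{theorem}

A simple cover of $S^3$ is \emph{ribbon fillable} if it extends to a non-singular simple cover of $D^4$ whose branch set is a ribbon surface, that is, a surface on which the radial function is Morse without interior local maxima.

\begin{theorem}[Piergallini--Zuddas]\label{thm:PZ}
Let $X$ be a compact connected $4$-manifold with connected non-empty boundary, and let $d\geq4$. Every ribbon fillable simple $d$-fold cover $\partial X\to S^3$ extends to a simple branched cover $X\to D^4$. Its branch surface can be taken embedded if $d\geq5$, and with only nodes as singularities if $d=4$.
\end{theorem}

This is \cite[Theorem~1.2]{PZ}, in the form stated in \cite[Section~6]{BPZ}. It is proved there in the PL category, with locally flat branch surfaces. Such surfaces can be smoothed, and PL homeomorphic smooth $4$-manifolds are diffeomorphic, so the distinction does not matter for us.

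\section{Surface bundles with a given fundamental class}\label{sec:bundles}

In this section we replace a $4$-manifold by a surface bundle which represents the same class in the homology of its fundamental group. We also find handlebodies which recover that group from the fiber. Singular fibers are removed by writing Dehn twists as products of commutators, as in \cite{EKKOS}.

\begin{proposition}\label{prop:bundle}
Let $W$ be a closed connected $4$-manifold, $K$ an aspherical complex with fundamental group $\pi$, and $c\colon W\to K$ a map inducing an isomorphism of fundamental groups. There exist a surface bundle $E\to B$, with fiber $\Sigma$ of genus at least $3$ over the basepoint, a map $f\colon E\to K$, and handlebodies $H_1,\dots,H_n$ with boundary $\Sigma$, $n\geq3$, with the following properties.
\begin{itemize}
\item[(a)] $f_*[E]=c_*[W]$ in $H_4(K)$.
\item[(b)] For every simple closed curve $\ell\subset B$, we have $f_*[E|_\ell]=0$ in $H_3(K)$.
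\item[(c)] $E$ contains a product subbundle $D\times B$, where $D\subset\Sigma$ is a disk.
\item[(d)] The map $\rho=f|_\Sigma$ induces a surjection $\rho_*\colon\pi_1(\Sigma)\to\pi$, whose kernel is normally generated by the meridians of $H_1,\dots,H_n$.
\item[(e)] Each closed $3$-manifold $H_1\cup_\Sigma H_j$, $j\geq2$, has free fundamental group.
\item[(f)] There is a one-holed torus $T\subset\Sigma$ containing meridians of $H_1,H_2,H_3$ which represent $a,b,a+b$ for some basis $a,b$ of $H_1(T;\Z)$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Theorem~\ref{thm:EF} to $W$. We may assume that the critical points lie in distinct fibers. Let $P$ be the fiber over a regular basepoint $*\in S^2$, and let $\gamma_1,\dots,\gamma_s\subset P$ be the vanishing cycles for a system of vanishing paths. The fibration has a section in $\partial N$, and removing $N$ does not change the fundamental group. Hence $c$ induces an isomorphism
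\begin{equation}\label{eq:pi}
\pi_1(P)/\langle\!\langle\gamma_1,\dots,\gamma_s\rangle\!\rangle\cong\pi.
\end{equation}
After a homotopy, $c|_N$ factors through the projection $N\to S^1\times\{*\}=\partial P$.

\smallskip
\textbf{Step 1: closing up the fibers.} Let $V$ be a handlebody of genus $3$, and set $H_1=(P\times[0,1])\mathbin{\natural}V$, where the boundary sum is taken in $P\times\{1\}$. Identify $P$ with $P\times\{0\}$ and put
\[\Sigma=\partial H_1,\qquad P'=\Sigma\setminus\Int P,\qquad U=\Sigma\cap\partial V.\]
Let $\mu\colon H_1\to P$ be a retraction which sends $V$ to a point. Fix a disk $D$ in the interior of $P'\setminus U$.

The closed manifold $E_0=(W\setminus\Int N)\cup(P'\times S^2)$ is an achiral Lefschetz fibration over $S^2$ with fiber $\Sigma$. Define $f_0\colon E_0\to K$ to be $c$ on the first piece and $(x,y)\mapsto c(\mu(x))$ on the second. Its restriction to the fiber over $*$ is $\rho=c\circ\mu|_\Sigma$. The difference $f_{0*}[E_0]-c_*[W]$ is represented by the closed manifold $(P'\times S^2)\cup-N$, whose map to $K$ factors through the surface $P$. Thus $f_{0*}[E_0]=c_*[W]$.

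\smallskip
\textbf{Step 2: removing the singular fibers.} Join $\gamma_i$ to $\partial U$ by an arc whose interior misses $\gamma_i\cup U\cup D$. Let $S_i\subset\Sigma\setminus D$ be a regular neighborhood of the union of $\gamma_i$, $U$ and this arc. It is a connected surface of genus $3$ with two boundary components, and $\rho_*$ is trivial on $\pi_1(S_i)$.

Let $\Omega_i\subset S^2$ be a small disk around the $i$-th critical value. Using the vanishing path, write
\[E_0|_{\Omega_i}=\bigl((\Sigma\setminus\Int S_i)\times\Omega_i\bigr)\cup L_i,\]
compatibly with the product structure on $P'\times S^2$. Here $L_i\to\Omega_i$ has regular fiber $S_i$ and one critical point. Projecting the first piece and collapsing $L_i$ to a point gives a map $k_i\colon E_0|_{\Omega_i}\to\Sigma/S_i$. On fundamental groups, $k_i$ is the quotient by the normal closure of $\pi_1(S_i)$. Since $K$ is aspherical, we may homotope $f_0$ near $E_0|_{\Omega_i}$ so that its restriction there is $g_i\circ k_i$ for some $g_i\colon\Sigma/S_i\to K$.

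The mapping class group of $S_i$ relative to its boundary is perfect, because $S_i$ has genus $3$ \cite[Section~5.1]{FM}. So the monodromy of $L_i$ is a product of commutators in this group. Consequently there are a compact surface $B_i$ with $\partial B_i=\partial\Omega_i$ and an $S_i$-bundle $L_i'\to B_i$, trivialized along $\partial S_i\times B_i$, which agrees with $L_i$ over the boundary circle. Put
\[E_i=\bigl((\Sigma\setminus\Int S_i)\times B_i\bigr)\cup L_i'.\]
Define $k_i'\colon E_i\to\Sigma/S_i$ in the same way as $k_i$. These two maps agree on the common boundary.

Replace each $E_0|_{\Omega_i}$ by $E_i$, and $f_0$ on it by $g_i\circ k_i'$. This gives a surface bundle $E\to B$ satisfying (c), and a map $f\colon E\to K$ with $f|_\Sigma=\rho$. The difference $f_*[E]-f_{0*}[E_0]$ is represented by the closed manifolds $E_i\cup-E_0|_{\Omega_i}$. They map to $K$ through the $2$-complexes $\Sigma/S_i$, so (a) holds.

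The class $[E|_\ell]$ is Poincar\'e dual to the pullback of the class dual to $\ell$, so it depends linearly on $[\ell]\in H_1(B;\Z)$. This group is generated by curves in the surfaces $B_i$. Over such a curve $f$ factors through a $2$-complex, which proves (b).

\smallskip
\textbf{Step 3: the handlebodies.} Let $a_k,b_k\subset U$, $k=1,2,3$, be standard meridians and longitudes of $V$, and let $T$ be a regular neighborhood of $a_1\cup b_1$. The map $\rho$ extends to $c\circ\mu\colon H_1\to K$. By \eqref{eq:pi}, the induced homomorphism
\[\pi_1(H_1)=\pi_1(P)*\langle b_1,b_2,b_3\rangle\longrightarrow\pi\]
is onto, and its kernel is normally generated by the curves $b_k$ and $\gamma_i$.

Let $\lambda_2=b_1$, and let $\lambda_3\subset T$ be a simple closed curve in the class $a_1+b_1$. Let $\lambda_4,\dots,\lambda_n$ consist of $b_2$, $b_3$ and, for each $i$, a band sum of $b_1$ and $\gamma_i$ along a band disjoint from $a_1$. Together with the meridians of $H_1$, the curves $\lambda_j$ normally generate $\ker\rho_*$.

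Each $\lambda_j$ meets some $a_k$ transversely in a single point. The boundary of a regular neighborhood of $\lambda_j\cup a_k$ then bounds a disk in $H_1$, which cuts off a solid torus with meridian $a_k$ and longitude $\lambda_j$. Define $H_j$ by replacing this solid torus with one whose meridian is $\lambda_j$. A complete system of meridians for $H_j$ consists of $\lambda_j$ and some meridians of $H_1$, which proves (d). The manifold $H_1\cup_\Sigma H_j$ is a connected sum of copies of $S^1\times S^2$, which proves (e). The curves $a_1,\lambda_2,\lambda_3$ give (f).
\end{proof}

\section{Folding surface bundles}\label{sec:fold}

We now describe the manifolds which will play the role of $Q$ in Theorem~\ref{thm:main}.

\begin{definition}[Folded bundle]\label{def:fold}
Let $E\to B$ be a surface bundle with fiber $\Sigma$ and a product subbundle $D\times B$. Let $H_1,\dots,H_n$, $n\geq3$, be handlebodies bounded by $\Sigma$. Trivialize $E$ over a disk $\Delta\subset B$ around the basepoint, compatibly with $D\times B$. Choose disjoint disks $\Delta_1,\dots,\Delta_n\subset\Int\Delta$, and put $C_j=\partial\Delta_j$ and $B^\circ=B\setminus\bigcup_j\Int\Delta_j$. The associated \emph{folded bundle} is the closed $4$-manifold
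\[Q=E|_{B^\circ}\cup\bigcup_{j=1}^n(H_j\times C_j),\]
glued along the manifolds $\Sigma\times C_j$. We write $\phi\colon Q\to B^\circ$ for the natural projection. The \emph{rank} of $Q$ is the rank $r\geq2$ of the free group $\pi_1(B^\circ)$.
\end{definition}

The first lemma is Sakuma's construction \cite{S}, carried out over each circle $C_j$.

\begin{lemma}\label{lem:unfold}
A folded bundle of rank $r$ has a double cover, branched over a non-empty union of disjoint embedded tori, which is a $\Sigma$-bundle over a surface of genus $r$.
\end{lemma}

\begin{proof}
Write $H_j$ as the product of a planar surface and an interval. Then $\Sigma$ is the double of that planar surface; let $\tau_j$ be the reflection of the double. The quotient of $\Sigma\times[-1,1]$ by $(x,t)\mapsto(\tau_jx,-t)$ is the mapping cylinder of $\Sigma\to\Sigma/\tau_j$, which is $H_j$. We obtain a double cover $\Sigma\times[-1,1]\to H_j$ branched over a link. It restricts to the identity at $t=1$ and to $\tau_j$ at $t=-1$.

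Take two copies of $E|_{B^\circ}$, with the same orientation. Join them by the manifolds $\Sigma\times[-1,1]\times C_j$, attached by the identity at one end and by $\tau_j\times\mathrm{id}$ at the other. The result is a double cover of $Q$, branched over the products of the above links with the circles $C_j$. The gluing maps preserve fibers, so it is also a $\Sigma$-bundle over the double of $B^\circ$, which has genus $r$. Its total space and base are orientable, so its fibers can be coherently oriented.
\end{proof}

Next we compute the invariants which appear in Theorem~\ref{thm:kreck}.

\begin{lemma}\label{lem:invariants}
Let $Q$ be the folded bundle associated to the data of Proposition~\ref{prop:bundle}. There is a map $Q\to K\times B^\circ$ which induces an isomorphism of fundamental groups and sends $[Q]$ to $c_*[W]\times[\mathrm{pt}]$. Moreover, the universal cover of $Q$ is not spin.
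\end{lemma}

\begin{proof}
Homotope $f$ so that $f(x,y)=\rho(x)$ on $\Sigma\times\Delta$. By (d) and the asphericity of $K$, the map $\rho$ extends to maps $\rho_j\colon H_j\to K$. Define $\bar f\colon Q\to K$ to be $f$ on $E|_{B^\circ}$ and $(x,y)\mapsto\rho_j(x)$ on $H_j\times C_j$. We show that $(\bar f,\phi)$ has the required properties.

The homotopy sequence of the bundle and (d) show that $\pi_1(E|_{B^\circ})\to\pi\times\pi_1(B^\circ)$ is onto, with kernel $\ker\rho_*\subset\pi_1(\Sigma)$. Attaching $H_j\times C_j$ kills exactly the normal closure of the meridians of $H_j$. By (d) again, $(\bar f,\phi)$ induces an isomorphism of fundamental groups.

Consider the two components of the image of $[Q]$ in
\[H_4(K\times B^\circ)=H_4(K)\oplus\bigl(H_3(K)\otimes H_1(B^\circ;\Z)\bigr).\]
The first is $\bar f_*[Q]$. Attaching the manifolds $H_j\times\Delta_j$ to $E\times[0,1]$ along $\Sigma\times\Delta_j\times\{1\}$ gives a cobordism over $K$ from $E$ to $Q$. Hence $\bar f_*[Q]=c_*[W]$ by (a).

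The second component is a homomorphism $H^1(B^\circ;\Z)\to H_3(K)$. It sends the class dual to a properly embedded arc or circle $\alpha$ to $\pm\bar f_*[\phi^{-1}(\alpha)]$. It suffices to consider circles, and arcs in $\Delta$ from $C_1$ to $C_j$, since these generate $H_1(B^\circ,\partial B^\circ;\Z)$. For circles the value is zero by (b). For the arcs, $\phi^{-1}(\alpha)\cong H_1\cup_\Sigma H_j$. By (e), any map from this manifold to $K$ factors up to homotopy through a graph, so the value is again zero.

For the last claim, choose a disk $\Delta'\subset\Delta\cap B^\circ$ which meets $\partial B^\circ$ in three arcs, one on each of $C_1,C_2,C_3$. Let $J\subset Q$ be the union of $T\times\Delta'$ with three $2$-handles, obtained by thickening the disks in $H_1,H_2,H_3$ bounded by the curves in (f). The manifold $J$ is simply connected, so it lifts to the universal cover of $Q$. A spin structure on $J$ would induce one on $T$ which bounds on each of the three curves. The associated quadratic form $\theta$ would then vanish on $a$, $b$ and $a+b$. This contradicts $\theta(a+b)=\theta(a)+\theta(b)+1\in\Z_2$.
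\end{proof}

The following lemma is the reason stable classification can be applied to folded bundles.

\begin{lemma}\label{lem:stabilize}
If $Q$ is a folded bundle of rank $r$, then $Q\cs(r-1)(S^2\times S^2)$ is also a folded bundle of rank $r$, whose fiber has genus larger by one.
\end{lemma}

\begin{proof}
\textbf{Step 1: a model with torus fibers.} Write $T^2=S^1_a\times S^1_b$. Let $Z$ be the folded bundle associated to $T^2\times B$ and to the solid tori $V_1=D^2_a\times S^1_b$ and $V_j=S^1_a\times D^2_b$ for $j\geq2$. Then
\[Z=\partial(Y\times D^2_b),\qquad\text{where}\quad Y=(B^\circ\times S^1_a)\cup(C_1\times D^2_a).\]
The surface $B^\circ$ is obtained from a collar of $C_1$ by attaching $r-1$ bands. So $Y$ is obtained from a solid torus by attaching $r-1$ copies of $(\text{band})\times S^1_a$, each along two meridional annuli. Each copy consists of a $1$-handle and a $2$-handle. The attaching circle of the $2$-handle runs along a meridian of the solid torus, over the $1$-handle, along another meridian and back. It is therefore null-homotopic in the union of the solid torus and the $1$-handles.

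It follows that $Y\times D^2$ is obtained from $\natural_r(S^1\times D^4)$ by attaching $r-1$ handles of index $2$ along null-homotopic circles. In the $4$-dimensional boundary these circles form a trivial link. Since $Y\times D^2$ is spin, we conclude that
\begin{equation}\label{eq:Z}
Z\cong r(S^1\times S^3)\cs(r-1)(S^2\times S^2).
\end{equation}
Both circle factors of $T^2$ bound disks in $Z$, so the projection $Z\to B^\circ$ induces an isomorphism of fundamental groups.

\smallskip
\textbf{Step 2: the fiberwise sum.} Thicken $D\subset\partial H_j$ to a ball $D\times[0,1]\subset H_j$, and set
\[A=(D\times B^\circ)\cup\bigcup_j\bigl(D\times[0,1]\times C_j\bigr)\subset Q.\]
Then $A\cong D\times B^\circ\cong\natural_r(S^1\times D^3)$. Define $A_Z\subset Z$ in the same way from a disk in $T^2$. Let $E'$ be the fiberwise connected sum of $E$ and $T^2\times B$ along these two product subbundles. It again contains a product disk subbundle. The folded bundle associated to $E'$ and to the handlebodies $H_j\mathbin{\natural}V_j$ is
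\[Q'=(Q\setminus\Int A)\cup(Z\setminus\Int A_Z).\]

The inclusion $A_Z\subset Z$ induces an isomorphism of fundamental groups. By \eqref{eq:Z}, there is a second copy $A_0\subset Z$ of $\natural_r(S^1\times D^3)$ with this property, whose complement is
\begin{equation}\label{eq:complement}
\natural_r(S^1\times D^3)\cs(r-1)(S^2\times S^2).
\end{equation}
After sliding $1$-handles, $A_Z$ and $A_0$ are regular neighborhoods of wedges of circles which represent the same basis of $\pi_1(Z)$. Homotopic embeddings of a graph in a $4$-manifold are isotopic, so $Z\setminus\Int A_Z$ is also diffeomorphic to \eqref{eq:complement}. Finally, every diffeomorphism of the boundary of $\natural_r(S^1\times D^3)$ extends over the interior \cite{LP}. Hence $Q'\cong Q\cs(r-1)(S^2\times S^2)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first construct covers of $M$ with the invariants found in Lemma~\ref{lem:invariants}.

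\begin{lemma}\label{lem:graph}
Let $M$ be a closed connected $4$-manifold. Let $\Lambda$ be a finite connected graph with $m\geq2$ vertices, in which every edge has distinct endpoints. There are a non-singular simple $m$-fold cover $q\colon M_\Lambda\to M$ and a map $\psi\colon M_\Lambda\to\Lambda$ such that $(q,\psi)\colon M_\Lambda\to M\times\Lambda$ induces an isomorphism of fundamental groups and sends $[M_\Lambda]$ to $m[M]\times[\mathrm{pt}]$.
\end{lemma}

\begin{proof}
For each edge $\epsilon$ choose a handlebody $G_\epsilon\subset M$ such that $\pi_1(G_\epsilon)\to\pi_1(M)$ is onto. By general position, these handlebodies can be taken to have disjoint regular neighborhoods $N_\epsilon$. Take one copy of $M$ for each vertex. For an edge $\epsilon$ with endpoints $v,w$, cut the copies $v$ and $w$ along $G_\epsilon$ and reglue them crosswise. This defines a simple cover $q$ branched over the surfaces $\partial G_\epsilon$, for which the $G_\epsilon$ are Seifert solids.

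Cutting $N_\epsilon$ along $G_\epsilon$ gives a collar of $\partial N_\epsilon$. So over $N_\epsilon$ the sheets $v$ and $w$ form a neck $\partial N_\epsilon\times[-1,1]$. The manifold $M_\Lambda$ is the union of these necks and of the pieces $M_v=M\setminus\bigcup_{\epsilon\ni v}\Int N_\epsilon$. Let $\psi$ collapse $M_v$ to $v$ and project each neck onto its edge.

The map $q$ induces isomorphisms $\pi_1(M_v)\to\pi_1(M)$, and it maps the fundamental group of each neck onto $\pi_1(M)$. Thus $(q,\psi)$ is a map of graphs of spaces over $\Lambda$ which is bijective on vertex groups and surjective on edge groups. By van Kampen's theorem it induces an isomorphism of fundamental groups.

The component of $(q,\psi)_*[M_\Lambda]$ in $H_4(M)$ is $m[M]$. The component in $H_3(M)\otimes H_1(\Lambda;\Z)$ is determined by the images in $M$ of the cross-sections of the necks. These are null-homologous, since $H_3(N_\epsilon)=0$.
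\end{proof}

\begin{lemma}\label{lem:local}
If $q\colon Q\to M$ is a non-singular simple cover of degree $m\geq2$ with $Q$ connected and $B_q\neq\emptyset$, then $Q\cs\CP$, $Q\cs\CPb$ and $Q\cs(S^2\times S^2)$ are also non-singular simple $m$-fold covers of $M$. The induced map of fundamental groups is unchanged.
\end{lemma}

\begin{proof}
The manifolds $\CP$ and $\CPb$ are the double covers of $S^4$ branched over the two standard projective planes \cite{Ku,Ma}, and $S^2\times S^2$ is the double cover branched over the unknotted torus. Take the connected sum of $B_q$ with the appropriate surface inside a small ball meeting $B_q$ in a trivial disk.
\end{proof}

We can now match the two constructions. We do this for every $m\geq 2$, since Theorem~\ref{thm:smooth} will need it.

\begin{theorem}\label{thm:tower}
Let $M$ be a closed connected $4$-manifold and let $m\geq2$. There are a non-singular simple $m$-fold cover $q\colon Q\to M$ and a non-singular double cover $s\colon X\to Q$, both surjective on fundamental groups, such that $X$ is a surface bundle with fiber and base of genus at least $2$.

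Moreover, $p=q\circ s$ is non-singular over the complement of a finite set $C\subset M$. There its branch set is the disjoint union of $q(B_s)\setminus C$, whose meridians act as transpositions, and $B_q\setminus C$, whose meridians act as products of two disjoint transpositions.
\end{theorem}

\begin{proof}
Let $K=K(\pi_1(M),1)$, and let $x\in H_4(K)$ be the image of $[M]$. Lemma~\ref{lem:graph}, applied to a tree with $m$ vertices, gives a manifold $W$ with fundamental group $\pi_1(M)$ which represents $mx$. Apply Proposition~\ref{prop:bundle} to $W$, and let $Q_0$ be the associated folded bundle, of rank $r$.

Choose a graph $\Lambda$ as in Lemma~\ref{lem:graph}, with $m$ vertices and first Betti number $r$. Fix a homotopy equivalence $\Lambda\simeq B^\circ$. Choose $u,v\geq1$ so that
\[Q_1=M_\Lambda\cs u\,\CP\cs v\,\CPb\]
has the same signature as $Q_0$. The universal cover of $Q_1$ is not spin. By Lemmas~\ref{lem:invariants} and~\ref{lem:graph}, both $Q_0$ and $Q_1$ have maps to the aspherical space $K\times B^\circ$ which induce isomorphisms of fundamental groups and represent $mx\times[\mathrm{pt}]$. Theorem~\ref{thm:kreck} gives
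\[Q:=Q_0\cs k_0(S^2\times S^2)\cong Q_1\cs k_1(S^2\times S^2).\]
After adding summands to both sides, we may assume that $r-1$ divides $k_0$.

The left side is then a folded bundle by Lemma~\ref{lem:stabilize}, so Lemma~\ref{lem:unfold} provides $s$. A double cover with non-empty branch set is surjective on fundamental groups. The right side is an $m$-fold cover of $M$, surjective on fundamental groups, by Lemmas~\ref{lem:graph} and~\ref{lem:local}. This provides $q$.

It remains to put $B_s$ in general position by an ambient isotopy of $Q$. Arrange that $B_s$ meets the surface $q^{-1}(B_q)$ transversely, in points with distinct images in $M$, and that at these points its tangent plane meets $\ker dq$ trivially. Then $q|_{B_s}$ is an immersion, and it is injective over a neighborhood of $B_q$. Elsewhere $q$ is a local diffeomorphism, so a further small isotopy makes $q|_{B_s}$ self-transverse. Let $C$ consist of its double points and of the points of $q(B_s)\cap B_q$.

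Over a point of $q(B_s)\setminus C$, the map $q$ is unramified and exactly one preimage lies in $B_s$. Over a point of $B_q\setminus C$, no preimage lies in $B_s$, and the single ramification point of $q$ has two preimages in $X$. This gives the stated description of $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $m=2$ in Theorem~\ref{thm:tower}. The four sheets of $p$ fall into two pairs, one over each sheet of $q$. Regard the pairs as the diagonals of a square. The monodromy preserves this partition, so it acts by symmetries of the square. A meridian of $q(B_s)$ exchanges the ends of one diagonal and fixes the other two vertices. A meridian of $B_q$ acts as an involution exchanging the two diagonals. Both are reflections.
\end{proof}

We end this section by showing that the intermediate manifold $Q$ is necessary.

\begin{proposition}\label{prop:two}
No surface bundle, of any fiber and base genus, is a non-singular double branched cover of $M=\CP\cs\CP$.
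\end{proposition}

\begin{proof}
Suppose that $X$ is such a bundle, and let $\iota$ be the covering involution. The invariant part of $H^*(X;\Q)$ is $H^*(M;\Q)$. In particular $b_2^+(X)\geq2$. A bundle whose fiber or base is a sphere has $b_2\leq2$ and signature zero, so both genera are positive and $X$ is aspherical.

The class $\omega\in H^2(X;\Q)$ dual to a fiber is a product of two classes pulled back from the first cohomology of the base. Since $b_1(M)=0$, the involution acts as $-1$ on $H^1(X;\Q)$, and so it fixes $\omega$. As $\omega^2=0$ and $M$ is definite, we get $\omega=0$. The Euler class of the vertical tangent bundle therefore vanishes on a fiber. Hence the fiber is a torus and $\chi(X)=0$.

By \eqref{eq:viro}, the fixed surface of $\iota$ has Euler characteristic $8$, so one of its components has finite fundamental group. Some lift of $\iota$ is then an involution of the contractible universal cover of $X$ whose fixed set has a closed surface as a component. This contradicts Smith theory, by which that fixed set is $\Z_2$-acyclic.
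\end{proof}

\section{Extending simple covers over the 4-ball}\label{sec:ball}

Throughout this section $d\geq4$. We say that a simple $d$-fold cover of $S^3$ \emph{bounds} if it extends to a non-singular simple cover of \emph{some} compact oriented $4$-manifold with boundary $S^3$. This property depends only on the cobordism class. It is preserved by mirror images and, through boundary connected sums, by split unions. Our goal is to show that the $4$-manifold can be replaced by $D^4$. We begin with the two covers of Example~\ref{ex:torus}.

\begin{lemma}\label{lem:nobound}
Neither $t_3$ nor $t_2$ bounds.
\end{lemma}

\begin{proof}
Fix $t\in\{t_2,t_3\}$. Consider simple $d$-fold covers $p\colon X\to M$ of closed, possibly disconnected $4$-manifolds which have exactly $k$ singular points, each modeled on the cone on $t$ with its complex orientation. If $t$ bounds, then such a cover exists with $k=1$.

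Let $F\subset M$ be the embedded surface obtained from $B_p$ by replacing each singularity with its Milnor fiber, and define
\[\delta(p)=\sigma(X)-d\,\sigma(M)+\tfrac12\,e(F)\in\tfrac12\Z.\]
Suppose that $p$ and $p'$ have the same number of singular points. Remove the conical neighborhoods, reverse the orientation of $p'$, and glue. The result is a non-singular simple cover of a closed manifold. Signatures and normal Euler numbers are additive under this gluing, and the contributions of the Milnor fibers cancel. So \eqref{eq:viro} gives $\delta(p)=\delta(p')$. Since $\delta$ is additive under disjoint union, it follows that $\delta(p)=k\,\delta_t$ for a rational constant $\delta_t$. We compute $\delta_t$ from examples, noting that $\delta$ is unchanged by adding disjoint trivial sheets.

A generic projection of a smooth cubic surface to $\CP$ is a simple $3$-fold cover, branched over a sextic whose singularities are six cusps \cite{Z}. Here $\delta=-5-3+18=10$, so $\delta_{t_3}=5/3$. This number is not in $\frac12\Z$, so $t_3$ does not bound.

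Next take the disjoint union of two double covers of $S^2\times S^2$, one branched over two horizontal spheres and the other over two vertical spheres. There are four nodes, and $e(F)=8$. Thus $\delta=4$ and $\delta_{t_2}=1$. A cover with exactly one node would therefore satisfy
\[\sigma(X)=d\,\sigma(M)-\tfrac12e(F)+1,\qquad\chi(X)=d\,\chi(M)-\chi(F)-2.\]
Away from the node, the sign of the monodromy defines a double branched cover. It extends over the smoothing, giving a double cover $X'\to M$ branched over $F$. Applying \eqref{eq:viro} to $X'$, we find
\[(\chi+\sigma)(X)-(\chi+\sigma)(X')=(d-2)(\chi+\sigma)(M)-1.\]
This is impossible, because $\chi+\sigma$ is even for every closed oriented $4$-manifold.
\end{proof}

Step~1 of the next proof is the argument of \cite[Section~7]{BK}, applied to simple covers. The groups $\Gamma_d$ are studied in \cite[Section~6]{BPZ}, where the conclusion of Step~2 also appears; we include a proof for completeness.

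\begin{proposition}\label{prop:fill}
Let $p\colon Y\to S^3$ be a simple $d$-fold cover with $Y$ connected. If $p$ bounds, then $p$ is ribbon fillable.
\end{proposition}

\begin{proof}
\textbf{Step 1: $[p]=0$ in $\Gamma_d$.} The manifold $Y$ is a simple $3$-fold cover of $S^3$ in a way that extends to a non-singular cover of $D^4$; see \cite{M78} or \cite[Corollary~1.2]{BK}. Add split unknots labeled $(3\,4),\dots,(d-1\;d)$. This gives a simple $d$-fold cover $p_0\colon Y\to S^3$ with $[p_0]=0$.

By Theorem~\ref{thm:BP}, $p$ is obtained from $p_0$ by Montesinos moves. The labels at the two ends of an inserted twist region agree, so two labeled bands split that region off as a trefoil or a Hopf link. Hence each move changes the cobordism class by $\pm[t_3]$ or $\pm[t_2]$. By Example~\ref{ex:torus},
\[[p]=i\,[t_3]+j\,[t_2],\qquad i\in\{0,1,2\},\quad j\in\{0,1\}.\]
If $j=1$, then $[t_2]=3[p]$. If $i\neq0$, then $[t_3]=\pm2[p]$. All multiples of $[p]$ bound, so both cases contradict Lemma~\ref{lem:nobound}. Thus $[p]=0$.

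\smallskip
\textbf{Step 2: removing maxima.} By Step~1, the branch link $L$ of $p$ bounds a labeled surface in $D^4$. Isotope it so that the radial function is Morse, with the local maxima above all other critical points. The part below the maxima is a labeled ribbon surface. Its boundary is the split union of $L$ and a labeled unlink.

Since $Y$ is connected, the monodromy group of $p$ is transitive and generated by transpositions, so it is the full symmetric group. Every transposition is therefore the monodromy of some meridian of $L$. Consequently we can join each component of the unlink to $L$ by a band along which the labels agree, avoiding the interiors of disjoint spanning disks of the unlink. Attaching these bands adds only saddles to the surface. The new boundary is isotopic to $L$ as a labeled link, by shrinking the disks and the bands.
\end{proof}

\section{Removing the singular points}\label{sec:sing}

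To prove Theorem~\ref{thm:smooth}, we gather all singular points in one ball and replace the cover over that ball, leaving the total space unchanged.

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Let $p=q\circ s\colon X\to M$ and $C$ be given by Theorem~\ref{thm:tower} with $m=d/2$.

\smallskip
\textbf{Step 1: choosing the ball.} The group $\pi_1(M\setminus B_p)$ acts transitively on the sheets. The stabilizer of a sheet maps onto $\pi_1(M)$, because $p$ is surjective on fundamental groups. Hence the kernel of $\pi_1(M\setminus B_p)\to\pi_1(M)$ also acts transitively. This kernel is generated by meridians, so finitely many meridians generate a transitive subgroup.

Represent these meridians by embedded arcs from the basepoint to $B_p\setminus C$. Add an arc to each component of $B_q$, and an arc to a small ball around each point of $C$. By general position, the arcs can be chosen to meet only at the basepoint, with interiors disjoint from $B_p$ and from the small balls. A thin neighborhood of the arcs and the balls is a $4$-ball $\mathbb B$, whose boundary we take transverse to $B_p$.

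The chosen meridians can be pushed into $\partial\mathbb B$, so $Y=p^{-1}(\partial\mathbb B)$ is connected. Every component of $p^{-1}(\mathbb B)$ maps onto $\mathbb B$, so $p^{-1}(\mathbb B)$ is connected as well. Set $M_0=M\setminus\Int\mathbb B$ and $X_0=p^{-1}(M_0)$. The cover $X_0\to M_0$ is non-singular. It fails to be simple only along $F_0=B_q\cap M_0$, and this surface has no closed components.

\smallskip
\textbf{Step 2: making the cover simple outside the ball.} Let $\nu\to F_0$ be a tubular neighborhood in $M_0$ disjoint from $q(B_s)$. The ramification points over $F_0$ form a surface $R\subset X_0$, and $R\to F_0$ is an unbranched double cover. Denote its covering involution by $\tau$, and let $\nu'\to R$ be the pullback of $\nu$. On the union $\widetilde\nu$ of the components of $p^{-1}(\nu)$ which meet $R$, the map $p$ factors as
\[\widetilde\nu\longrightarrow\nu'\longrightarrow\nu.\]
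The first map is a double cover branched over the zero section, and the second is an unbranched double cover.

Sections $\xi$ of $\nu'$ satisfying $\xi(\tau y)=-\xi(y)$ are the sections of a rank $2$ vector bundle over $F_0$. Since $F_0$ has the homotopy type of a graph, there is a small nowhere-zero section $\xi$ of this kind. Choose a fiber-preserving diffeomorphism of $\nu'$ which carries the zero section to $\xi$ and is the identity near the boundary of each fiber. Insert it between the two maps above, and leave $p$ unchanged outside $\widetilde\nu$.

We obtain a branched cover $p_0\colon X_0\to M_0$ between the same manifolds. In each fiber of $\nu$, the old branch point has been replaced by two distinct simple branch points $\pm\xi(y)$. Hence $p_0$ is non-singular and simple.

\smallskip
\textbf{Step 3: refilling the ball.} The simple cover $p_0|_Y\colon Y\to\partial\mathbb B$ has connected total space, and it bounds because it extends over $M_0$. By Proposition~\ref{prop:fill} it is ribbon fillable. Theorem~\ref{thm:PZ} extends it to a simple branched cover $p_1\colon p^{-1}(\mathbb B)\to\mathbb B$, whose branch surface is embedded if $d\geq6$ and has only nodes if $d=4$. The union $p_0\cup p_1\colon X\to M$ is the required cover.
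\end{proof}

\end{document}
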